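# Quartic Affine Extractors for Sublinear Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** An affine extractor is a map on $\mathbb F_q^n$ whose value is nearly uniform on every affine subspace of a prescribed dimension $\delta n$. Quadratic maps cannot go below $\delta=1/2$. In the explicit constructions known to us, the degree grows without bound as $\delta$ tends to zero.

We remove this dependence. For every fixed finite field and every $\delta>0$, we construct an affine extractor of degree four with $\Omega(n)$ output symbols and error $q^{-\Omega(n)}$. More generally, for every fixed $t\ge1$, degree $2t+2$ suffices for dimension
$$\frac{n}{(\log n)^{ct}},$$
with $m=n^{1-o(1)}$ output symbols and error $q^{-m}$. Here $c>0$ depends only on $q$. The construction uses the technique of Mahdavifar and Vardy for recovering lost rate from Frobenius conjugates.

**Index Terms:** affine extractor, low-degree polynomial, Frobenius conjugates, rank condenser

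## I. Introduction

Affine extractors are a standard source of explicit hard functions. A function that is nonconstant on every large affine subspace, called an *affine disperser*, survives many linear substitutions. This property underlies the $3.1n-o(n)$ circuit lower bound of [17]. An extractor is required in addition to be nearly uniform on each such subspace.

Our subject is the algebraic degree of explicit affine extractors. A quadratic polynomial is always constant on a subspace of dimension $n/2-O(1)$. In contrast, a random polynomial of fixed degree $d\ge3$ over $\mathbb F_2$ is a disperser for dimension $O(n^{1/(d-1)})$, which is optimal [10]. Explicit polynomials have stayed close to the quadratic barrier. Ben-Sasson and Kopparty [2] gave a cubic disperser for dimension about $2n/5$ and a quartic one for dimension about $n/3$. Bourgain [3] reached $\delta n$ for every constant $\delta$, with a degree that depends on $\delta$. To our knowledge, it has remained open whether any explicit family of bounded degree works for dimension $o(n)$, even as a disperser.

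We show that degree four is enough. The usual approach cuts the input into blocks, produces one term from each block, and adds the terms. Cancellation is prevented by giving the terms different degrees. In our construction, each term is a product of two quadratic maps, and the terms differ in the *length* of their first factor. That factor reads one block, while the second factor reads a linear image of the whole input.

The obstacle is that both factors must be useful in the same term. Only about a $\delta$ fraction of the blocks need be useful, so nearly all of the linear images must be. Polynomial interpolation over an extension field yields such a family of images. However, a direct analysis loses a factor equal to the degree of the extension. Mahdavifar and Vardy [1] met the same loss in list-decoding subspace codes, and they recovered it by adjoining Frobenius conjugates that are never transmitted. Section III applies their idea to our problem.

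Section IV gives the quartic extractor. Section V uses products of $t+1$ factors in order to lower the dimension further. The final parameters are stated in Theorem 12 and Corollary 13. Section VI discusses what remains open.

## II. Prior Work

This section recalls the known constructions and the tools that we need. The field $\mathbb F=\mathbb F_q$ is fixed, and constants may depend on $q$. We write $[s]=\{1,\dots,s\}$.

**Definition 1.** A map $\mathrm{Ext}:\mathbb F^n\to\mathbb F^m$ is a $(k,\varepsilon)$ *affine extractor* if $\mathrm{Ext}(x)$ is within statistical distance $\varepsilon$ of uniform whenever $x$ is uniform on an affine subspace of dimension at least $k$. Its *degree* is the largest degree of its coordinate polynomials. It is *explicit* if it can be evaluated deterministically in time polynomial in $n$.

Over $\mathbb F_2$, Bourgain's extractor was extended to dimension $n/\sqrt{\log\log n}$ by Yehudayoff [4] and Li [5], and to nearly $n/\log\log n$ by Li and Zhong [6]. Much smaller dimensions are attainable when the degree is unrestricted. These include polylogarithmic dimension with polynomially small error [7], logarithmic dimension with constant error [8], and dimension $n^{1-\Omega(1)}$ with negligible error [9]. Our improvement concerns the degree.

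The division into blocks follows [3], [5]. Blocks of geometrically decreasing length are an old device in extractor constructions [18]. The repeated squaring in Section V is a variant of the usual method for bounding correlation with polynomials [15].

Fix a nontrivial additive character $\psi$ of $\mathbb F$. For a function $f$ and an affine subspace $H$, put
$$\operatorname{bias}_H(f)=\bigl|\mathbb E_{x\in H}\,\psi(f(x))\bigr|.$$
By Parseval's identity, if every nonzero linear combination of $m$ functions has bias at most $\varepsilon$, then their joint distribution is within $q^{m/2}\varepsilon$ of uniform. We refer to this as the XOR lemma.

We identify $\mathbb F^b$ with $\mathbb F_{q^b}$, which can be constructed in polynomial time [16]. Its nonzero linear functionals are the maps $y\mapsto\operatorname{Tr}(\nu y)$ with $\nu\ne0$.

By *quadratic* we mean of degree at most two. For a quadratic polynomial $P$ and a subspace $V$, let $\operatorname{rk}_V(P)$ be the rank on $V\times V$ of the bilinear form
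$$P(u+v)-P(u)-P(v)+P(0).$$
This rank is subadditive in $P$. It drops by at most $2c$ when $V$ is replaced by a subspace of codimension $c$. Squaring the character sum shows that, for every coset $H$ of $V$,
$$\operatorname{bias}_H(P)\le q^{-\operatorname{rk}_V(P)/2}.\tag{1}$$
For a quadratic map $S:\mathbb F^n\to\mathbb F^a$, let $\operatorname{rk}_V(S)$ be the least rank of a nonzero linear combination of its coordinates. Fourier inversion and (1) give
$$\operatorname{rk}_V(S)\ge2a\quad\Longrightarrow\quad\max_s\Pr_{x\in H}[S(x)=s]\le2q^{-a}.\tag{2}$$

We use the following theorem on dimension expanders.

**Theorem 1** ([11], see also [12]). *There are absolute constants $d_0$ and $0<\alpha\le1$ with the following property. For every sufficiently large $s$, one can construct in polynomial time linear maps $T_1,\dots,T_{d_0}$ on $\mathbb F^s$ such that $\dim\sum_iT_iU\ge(1+\alpha)\dim U$ for every subspace $U$ of dimension at most $s/2$.*

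Li and Zhong [6] derived from it a linear condenser over $\mathbb F_2$. The appendix proves the version for general $q$.

**Lemma 2.** *There is an absolute constant $0<\beta\le1/2$ with the following property. For each $0<\gamma\le1/2$, there are integers $D=\gamma^{-O(1)}$ and $r=O(\log(1/\gamma))$, depending only on $\gamma$, such that whenever $n$ is a power of two and $\ell=n/2^r$ exceeds an absolute constant, there are explicit linear maps $A_1,\dots,A_D:\mathbb F^n\to\mathbb F^\ell$ satisfying*
$$\max_i\dim A_i(V)\ge(1/2+\beta)\ell$$
*for every subspace $V$ of dimension at least $\gamma n$.*

Finally, we recall the technique of [1]. There the message polynomial has coefficients in $\mathbb F_q$ and is evaluated in $\mathbb F_{q^h}$, which appears to reduce the rate by a factor of $h$. The decoder compensates by raising the received vectors to the powers $q^j$. This supplies new interpolation constraints without enlarging the codeword.

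## III. Finding Two Useful Factors

Lemma 2 guarantees one good map, whereas we need almost every map to be good. Section III-A describes a first attempt, and Section III-B repairs its loss of rate. Section III-C produces the quadratic maps used in the rest of the paper.

Fix $0<\delta\le1/2$. Until Section V-C, we assume that $n$ is a power of two and that $n\ge\delta^{-C_0}$ for a sufficiently large constant $C_0$. This makes the divisions by powers of two below exact, and it allows each use of Lemma 2.

### A. Interpolating the maps

Let $K=\mathbb F_{q^h}$ with $q^h\ge D$, and suppose that $\ell=hu$. Regard each $A_i$ as an $\mathbb F$-linear map into $K^u$. Choose distinct $\theta_1,\dots,\theta_D\in K$, with Lagrange polynomials $p_1,\dots,p_D$, and put
$$A(\theta)=\sum_{i=1}^Dp_i(\theta)A_i\qquad(\theta\in K).$$
Passing a curve through the outputs is the merger of Dvir and Wigderson [13].

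Counting the roots of a minor shows that the $K$-span of $A(\theta)V$ is large for most $\theta$. But this span has dimension at most $u=\ell/h$. We need the $\mathbb F$-dimension of $A(\theta)V$ to exceed $\ell/2$.

### B. Recovering the rate from conjugates

As in [1], we adjoin conjugates while leaving the output unchanged. We omit the last few conjugates so that the degree of the minor stays small. Its roots are then counted with multiplicity, as in [14].

**Lemma 3.** *Let $0\le\kappa<h$, let $V\subseteq\mathbb F^n$ be a subspace, and put $R=\max_i\dim A_i(V)$. Then*
$$\dim_{\mathbb F}A(\theta)V>R-(\kappa+1)u$$
*for all but at most $Dq^{h-\kappa}$ elements $\theta\in K$.*

*Proof.* For a matrix $G$, let $G^{[s]}$ denote its entrywise $q^s$-th power. If $G$ has entries in $K$, then the $\mathbb F$-dimension of the span of its columns equals the $K$-rank of the matrix obtained by stacking $G^{[0]},\dots,G^{[h-1]}$. Indeed, write $G=\sum_i\omega_iG_i$, where the $\omega_i$ form a basis of $K$ over $\mathbb F$ and the $G_i$ have entries in $\mathbb F$. The stack of conjugates is obtained from the stack of the $G_i$ by applying the invertible Moore matrix $(\omega_i^{q^s})$.

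Let $v_1,\dots,v_k$ be a basis of $V$. Let $G(T)$ be the $u\times k$ matrix over $K[T]$ whose $j$-th column is $\sum_ip_i(T)A_iv_j$. Stack the matrices $G(T)^{[s]}$ for $0\le s<h-\kappa$ to form $\widehat G(T)$. By the preceding paragraph,
$$\dim_{\mathbb F}A(\theta)V\ge\operatorname{rank}\widehat G(\theta).$$
Only $\kappa u$ rows were omitted, so $\widehat G(\theta_i)$ has rank at least $R'=R-\kappa u$ for some $i$.

If $R'<u$, the claim is trivial. Otherwise, choose an $R'\times R'$ submatrix of $\widehat G(T)$ with nonzero determinant. The degree of this determinant is at most
$$u(D-1)\sum_{s<h-\kappa}q^s\le uDq^{h-\kappa}.$$
At an exceptional $\theta$, the submatrix has corank at least $u$. After constant row operations, $u$ of its rows are divisible by $T-\theta$. Thus $\theta$ is a root of multiplicity at least $u$, and the bound follows. ∎

From now on, $D$ and $\ell$ are those of Lemma 2 with $\gamma=\delta/4$.

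**Corollary 4.** *There are a power of two $N$ with $8/\delta\le N\le\delta^{-O(1)}$ and explicit linear maps $L_1,\dots,L_N:\mathbb F^n\to\mathbb F^\ell$ with the following property. If $\dim V\ge\delta n/4$, then fewer than $\delta N/8$ indices $j$ fail to satisfy*
$$\dim L_j(V)\ge(1+\beta)\ell/2.$$

*Proof.* Put $\kappa=\lceil\log_q(16D/\delta)\rceil$. Let $h$ be the least power of two with $h\ge2(\kappa+1)/\beta$, and let $N$ be the largest power of two with $N\le q^h$. Then $N$ lies in the stated range. Take as the $L_j$ the maps $A(\theta)$ for $N$ distinct elements $\theta$. The loss in Lemma 3 is $(\kappa+1)\ell/h\le\beta\ell/2$, and the number of exceptions is at most $\delta q^h/16<\delta N/8$. ∎

### C. Matching a map with a block

For even $s$, let $\Pi:\mathbb F^s\to\mathbb F^{s/2}$ multiply the two halves of its argument in $\mathbb F_{q^{s/2}}$. Each form $\operatorname{Tr}(\nu yy')$ with $\nu\ne0$ has rank $s$. Hence, for a linear map $L$ into $\mathbb F^s$,
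$$\dim L(V)\ge(1+\beta)s/2\quad\Longrightarrow\quad\operatorname{rk}_V(\Pi\circ L)\ge\beta s.\tag{3}$$

Write $x=(x_1,\dots,x_N)$ with blocks of length $n/N$. Lemma 2, applied at this length with $\gamma=\delta/4$, gives maps $A'_1,\dots,A'_D$ into $\mathbb F^{\ell/N}$. Define
$$W_j(x)=\Pi(L_jx),\qquad Z_{j,i}(x)=\Pi(A'_ix_j),\qquad\rho=\beta\ell/N.$$
Each of these quadratic maps has at least $\rho$ coordinates. Moreover,
$$D,N\le\delta^{-O(1)},\qquad\rho\ge\delta^{O(1)}n.\tag{4}$$
For a subspace $V$, let $V_j$ consist of its vectors whose first $j-1$ blocks vanish.

**Lemma 5.** *If $\dim V\ge\delta n$, there are $g\in[N]$ and $i\in[D]$ such that*
$$\operatorname{rk}_{V_g}(Z_{g,i})\ge\rho\qquad\text{and}\qquad\operatorname{rk}_{V_{g+1}}(W_g)\ge\rho.$$

*Proof.* The projection of $V_j$ onto block $j$ has dimension
$$k_j=\dim V_j-\dim V_{j+1}\le n/N.$$
Let $p$ be the largest index with $\dim V_{p+1}\ge\delta n/4$. Then $\dim V_{p+1}<\delta n/4+n/N\le3\delta n/8$, so $\sum_{j\le p}k_j>5\delta n/8$.

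The indices with $k_j<\delta n/(4N)$ contribute at most $\delta n/4$ to this sum. Therefore more than $3\delta N/8$ indices $j\le p$ satisfy $k_j\ge\delta n/(4N)$. By Corollary 4, one of them, say $g$, also satisfies $\dim L_g(V_{p+1})\ge(1+\beta)\ell/2$.

Since $V_{p+1}\subseteq V_{g+1}$, the bound for $W_g$ follows from (3). The bound for $Z_{g,i}$ follows from (3) and Lemma 2, applied to the projection of $V_g$ onto block $g$. ∎

## IV. Extractors of Degree Four

We now add the products of the two factors. The lengths are chosen so that the first factor of any term is longer than the first factors of all later terms combined.

### A. Construction

For $a\le\rho$, let $W_j^{(a)}$ consist of the first $a$ coordinates of $W_j$. Let $Z_j^{(a)}\in\mathbb F^{Da}$ be the concatenation of the first $a$ coordinates of each of $Z_{j,1},\dots,Z_{j,D}$. A vector of length at most $b$ is regarded as an element of $\mathbb F_{q^b}$ by appending zeros.

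**Construction A.** Put
$$a=\left\lfloor\frac{\rho}{4D(4D+1)^{N-1}}\right\rfloor,\qquad a_j=a(4D+1)^{N-j},\qquad b=Da_1.$$
Given $x$, compute
$$\Phi(x)=\sum_{j=1}^NZ_j^{(a_j)}(x)\,W_j^{(b)}(x)\in\mathbb F_{q^b}$$
and output its first $m$ coordinates.

### B. Correctness of the construction

Fix a subspace $V$ with $\dim V\ge\delta n$, and let $g$ be given by Lemma 5. We first show that no quadratic polynomial can cancel the $g$-th term.

**Lemma 6.** *Let $r,b,c$ be integers with $Dr\le b\le\rho$ and $4r+2c\le\rho$. Let $H$ be a coset of a subspace $U$ of codimension at most $c$ in $V_g$. Then, for every nonzero $\nu\in\mathbb F_{q^b}$ and every quadratic polynomial $P$,*
$$\operatorname{bias}_H\Bigl(\operatorname{Tr}\bigl(\nu Z_g^{(r)}W_g^{(b)}\bigr)+P\Bigr)\le3q^{-r}.$$

*Proof.* The subspace $U'=U\cap V_{g+1}$ has codimension at most $c$ in $V_{g+1}$. On each coset of $U'$, the map $Z_g^{(r)}$ has a constant value $z$, and our function equals the quadratic polynomial
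$$P_z=\operatorname{Tr}\bigl(\nu zW_g^{(b)}\bigr)+P.$$
If $z\ne z'$, then $P_z-P_{z'}$ is a nonzero linear combination of coordinates of $W_g$. Its rank on $U'$ is at least $\rho-2c\ge4r$. By subadditivity, at most one value $z_0$ satisfies $\operatorname{rk}_{U'}(P_{z_0})<2r$.

By (1), the bias is at most $q^{-r}$ on every coset with $z\ne z_0$. Also, $\operatorname{rk}_U(Z_{g,i})\ge\rho-2c\ge2r$ for the index $i$ of Lemma 5. By (2), the cosets with $z=z_0$ cover at most a $2q^{-r}$ fraction of $H$. ∎

**Corollary 7.** *Assume the hypotheses of Lemma 6, with $r\ge8$. Let $Y$ be a quadratic map taking at most $q^{r/4}$ values. Suppose that, on each level set of $Y$ in $H$, the function $f-\operatorname{Tr}(\nu Z_g^{(r)}W_g^{(b)})$ agrees with some quadratic polynomial. Then $\operatorname{bias}_H(f)\le q^{-r/2}$.*

*Proof.* The indicator of $Y(x)=y$ is the average over $\xi$ of $\psi(\xi\cdot(Y(x)-y))$, and each of these phases is quadratic. By Lemma 6, each level set contributes at most $3q^{-r}$ in absolute value to $\mathbb E_H\,\psi(f)$. The total is at most $3q^{-3r/4}\le q^{-r/2}$. ∎

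**Theorem 8.** *If $1\le m\le a/8$, Construction A is an explicit $(\delta n,q^{-m})$ affine extractor of degree at most four.*

*Proof.* Multiplication in $\mathbb F_{q^b}$ is bilinear over $\mathbb F$, which gives the degree bound. Every step takes polynomial time.

Let $\mu\ne0$, and let $H$ be a coset of $V_g$. For $j<g$, the factor $Z_j^{(a_j)}$ is constant on $H$. The map $Y=(Z_j^{(a_j)})_{j>g}$ has
$$D\sum_{j>g}a_j\le a_g/4$$
coordinates. Once $Y$ is fixed, every term of $\Phi$ other than the $g$-th is quadratic on $H$. Corollary 7, with $r=a_g$ and $c=0$, gives
$$\operatorname{bias}_H(\operatorname{Tr}(\mu\Phi))\le q^{-a/2}.$$
Every coset of $V$ is a disjoint union of cosets of $V_g$, so it satisfies the same bound. The XOR lemma completes the proof. ∎

### C. Extractor parameters

By (4), we have $a\ge\lfloor n\,2^{-\delta^{-O(1)}}\rfloor$. For constant $\delta$, the output length is therefore $\Omega(n)$ and the error is $q^{-\Omega(n)}$. Thus the parameters of Bourgain's theorem are attained in degree four.

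## V. Extractors of General Degree

Construction A assigns a separate length to each term, so it accommodates only $O(\log n)$ terms. We now assign a set of $t$ lengths to each term. With $J$ available lengths, this accommodates $\binom Jt$ terms.

### A. Construction

Fix $t\ge1$ and put $J=\lceil tN^{1/t}\rceil$, so that $\binom Jt\ge(J/t)^t\ge N$. Choose $N$ distinct sequences
$$1\le e_{j,1}<\dots<e_{j,t}\le J\qquad(j\in[N]),$$
listed in decreasing lexicographic order. Put
$$\lambda=4tDN,\qquad a=\left\lfloor\frac{\rho}{2t(t+1)DN\lambda^{J-1}}\right\rfloor,\qquad a(e)=a\lambda^{e-1}.$$
Finally, let $b=D\,a(J)$ and $M=N(t+1)b$. These choices ensure that
$$2tM\le\rho.\tag{5}$$

**Construction B.** For $j\in[N]$, define quadratic maps into $\mathbb F_{q^b}$ by
$$S_{j,p}=W_j^{(a(e_{j,p}))}\quad(p<t),\qquad S_{j,t}=Z_j^{(a(e_{j,t}))},\qquad S_{j,t+1}=W_j^{(b)}.$$
Given $x$, output the first $m$ coordinates of
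$$\Phi(x)=\sum_{j=1}^N\prod_{p=1}^{t+1}S_{j,p}(x).$$

### B. Correctness of the construction

Assume that $a\ge8$. Fix $V$ and $g$ as before, and abbreviate $e_i=e_{g,i}$. The factors together form a quadratic map $S:\mathbb F^n\to\mathbb F^M$.

Introduce a variable $s_{j,p}\in\mathbb F_{q^b}$ for each factor. The *level* of this variable, and of the factor, is $e_{j,p}$ if $p\le t$, and is $J+1$ otherwise. Let $Y_i$ consist of all factors of level less than $e_i$. There are at most $tN$ of them, each of length at most $D\,a(e_i)/\lambda$. Hence
$$Y_i\text{ takes at most }q^{a(e_i)/4}\text{ values}.\tag{6}$$

We will remove the factors of the $g$-th product one at a time. The next definition describes what remains at each stage.

**Definition 2.** A *term* is a function $\operatorname{Tr}(\nu\prod_{p\in I}s_{j,p})$ with $I\subseteq[t+1]$. For $i\in[t]$, a term is *$i$-minor* if one of the following holds:

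1. It has at most $t+1-i$ variables.
2. It has exactly $t+2-i$ variables and, for some $l\in\{i,\dots,t\}$, at most $t+1-l$ of them have level at least $e_l$. We call $l$ a *witness*.

Let $\mathcal G_i$ be the set of functions of the form
$$\operatorname{Tr}(\nu\,s_{g,i}\cdots s_{g,t+1})+(\text{a sum of $i$-minor terms}),\qquad\nu\ne0.$$

**Lemma 9.** *Let $i<t$ and $G\in\mathcal G_i$. Suppose that $\Delta$ vanishes in all positions of level less than $e_i$ and that $\Delta_{g,i}\ne0$. Then $G(s+\Delta)-G(s)$ belongs to $\mathcal G_{i+1}$.*

*Proof.* The difference of a term is a sum of terms, each obtained by deleting one or more variables of level at least $e_i$. Any resulting term with at most $t-i$ variables is $(i+1)$-minor. It remains to consider the deletion of one variable from a term with $t+2-i$ variables.

Suppose that the original term is $i$-minor. A witness $l>i$ remains a witness. If $i$ is a witness, then at most $t-i$ variables of level at least $e_i$ remain, so $i+1$ is a witness.

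Now consider the main term. Deleting $s_{g,i}$ gives the new main term, with coefficient $\nu\Delta_{g,i}\ne0$. Any other deletion leaves $s_{g,i}$ and $t-i$ further variables. Since $e_i<e_{i+1}$, the result has witness $i+1$. ∎

**Lemma 10.** *Let $i\in[t]$ and $G\in\mathcal G_i$. Let $H$ be a coset of a subspace $U$ of codimension at most $(i-1)M$ in $V_g$. Then*
$$\operatorname{bias}_H(G\circ S)\le q^{-a(e_i)/4}.$$

*Proof.* Write $r=a(e_i)$. Since $2r\le M$, inequality (5) gives
$$4r+2(i-1)M\le\rho.\tag{7}$$
We use downward induction on $i$.

A $t$-minor term has at most one variable of level at least $e_t$. It therefore becomes quadratic in $x$ once $Y_t$ is fixed. The case $i=t$ follows from (6), (7) and Corollary 7.

Let $i<t$. Split $H$ according to the value of $Y_i$ and apply the Cauchy–Schwarz inequality. By (6),
$$\operatorname{bias}_H(G\circ S)^2\le q^{r/4}\,\mathbb E_{v\in U}\mathbb E_{x\in H}\Bigl[\mathbf 1_{Y_i(x+v)=Y_i(x)}\,\psi\bigl(G(S(x+v))-G(S(x))\bigr)\Bigr].$$
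For fixed $v$, the map $x\mapsto S(x+v)-S(x)$ is affine. Its nonempty fibers in $H$ are cosets of a subspace of codimension at most $iM$ in $V_g$. We distinguish three kinds of fibers according to their value $\Delta$.

- If $\Delta$ is nonzero in a position of level less than $e_i$, the indicator vanishes on the fiber.
- The fibers with $\Delta_{g,i}=0$ have total measure, averaged over $v$, equal to the collision probability of $W_g^{(r)}$ on $H$. Lemma 5 and (7) give $\operatorname{rk}_U(W_g)\ge2r$. By (2), this measure is at most $2q^{-r}$.
- On every other fiber, Lemma 9 applies. By induction, the average over the fiber has absolute value at most $q^{-a(e_{i+1})/4}$. This is at most $q^{-r}$, since $\lambda\ge4$.

The squared bias is therefore at most $3q^{-3r/4}\le q^{-r/2}$. ∎

**Theorem 11.** *If $1\le m\le a/8$, Construction B is an explicit $(\delta n,q^{-m})$ affine extractor of degree at most $2t+2$.*

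*Proof.* Each summand is a product of $t+1$ explicit quadratic maps, which gives the degree and the running time.

Let $\mu\ne0$, and let $H$ be a coset of $V_g$. For $j<g$, the factor $S_{j,t}$ is constant on $H$. Absorbing it into the coefficient leaves a term with $t$ variables, which is $1$-minor.

For $j>g$, the lexicographic ordering gives an $l$ with $e_{j,l}<e_l$. In the $j$-th term, only $s_{j,l+1},\dots,s_{j,t+1}$ can have level at least $e_l$. This term is also $1$-minor.

Thus $\operatorname{Tr}(\mu\Phi)$ agrees on $H$ with $G\circ S$ for some $G\in\mathcal G_1$. By Lemma 10, its bias is at most $q^{-a/4}\le q^{-2m}$. Averaging over the cosets of $V_g$ in a coset of $V$, and applying the XOR lemma, gives the claim. ∎

### C. Extractor parameters

We now remove the restriction that $n$ be a power of two and collect the estimates.

**Theorem 12.** *For every prime power $q$, there is a constant $C$ with the following property. Let $t\ge1$ and $0<\delta\le1/2$, and put*
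$$\Gamma=(t/\delta)^{\,Ct\,\delta^{-C/t}}.$$
*For every $n\ge\Gamma$, there is an explicit $(\delta n,q^{-m})$ affine extractor $\mathbb F_q^n\to\mathbb F_q^m$ of degree at most $2t+2$, where $m=\lfloor n/\Gamma\rfloor$.*

*Proof.* Pad the input with zeros to the next power of two, and use Construction B with $\delta/2$ in place of $\delta$. For large $C$, the assumption $n\ge\Gamma$ implies the size condition of Section III.

By (4), there is a constant $C_1$ such that $D,N\le\delta^{-C_1}$ and $\rho\ge\delta^{C_1}n$. Consequently,
$$\lambda\le(t/\delta)^{2C_1+2},\qquad J+1\le3t\,\delta^{-C_1/t}.$$
Since $2t(t+1)DN\le\lambda^2$, we have $a\ge\lfloor\rho\lambda^{-J-1}\rfloor$. For large $C$, this is at least $\lfloor8n/\Gamma\rfloor\ge8m$. Theorem 11 now applies. ∎

**Corollary 13.** *There is a constant $c=c(q)>0$ such that, for every fixed $t\ge1$, there are explicit affine extractors of degree at most $2t+2$ for dimension $n/(\log n)^{ct}$. They have output length $m=n^{1-o(1)}$ and error $q^{-m}$.*

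*Proof.* Take $c=1/(2C)$ and $\delta=(\log n)^{-ct}$. Then $\log\Gamma=O_t(\sqrt{\log n}\,\log\log n)$. ∎

## VI. Discussion and Conclusions

We have constructed explicit affine extractors of degree four for sublinear dimension over every fixed finite field. This has a consequence in circuit complexity. Li and Yang [17] proved that an affine disperser over $\mathbb F_2$ for dimension $o(n)$ requires $3.1n-o(n)$ gates over the full binary basis. By Corollary 13, their bound holds for an explicit quartic polynomial.

Two questions remain. Degree two cannot reach sublinear dimension and degree four can, but our method does not decide whether explicit cubic polynomials can do so. Replacing either factor in Construction A by a short linear map fails, because all of those maps vanish together on a large subspace.

The second question is whether explicit polynomials of bounded degree can reach dimension $n^{1-\Omega(1)}$, as random ones do. Only logarithmically many geometrically separated lengths are available, so our construction gains a polylogarithmic factor for each fixed degree. A polynomial gain would need another way to keep the terms from cancelling.

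## Appendix

We prove Lemma 2, following the construction of [6]. Put $\eta=\alpha/(2d_0+4)$. For large even $s$, consider the $d_0+2$ maps from $\mathbb F^s\times\mathbb F^s$ to $\mathbb F^s$ that send $(x,y)$ to
$$x,\qquad y,\qquad x+T_iy\quad(i\in[d_0]).$$
We claim that a subspace $V$ of dimension $k$, with $0<k\le s$, has an image of dimension greater than $(1+\eta)k/2$ under one of them.

Suppose otherwise. Let $X=\{x:(x,0)\in V\}$ and $Y=\{y:(0,y)\in V\}$. The bounds on the two projections show that the dimensions of $X$ and $Y$ lie between $(1-\eta)k/2$ and $(1+\eta)k/2$. The space $X+T_iY$ lies in one of the images, so its dimension exceeds $\dim X$ by at most $\eta k$. Hence
$$\dim\sum_iT_iY\le\bigl(1+(2d_0+1)\eta\bigr)k/2.$$
On the other hand, apply Theorem 1 to a subspace of $Y$ of dimension $\min(\dim Y,s/2)$. This gives
$$\dim\sum_iT_iY\ge(1+\alpha)(1-\eta)k/2\ge\bigl(1+(2d_0+2)\eta\bigr)k/2,$$
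which is a contradiction.

Call the ratio of the dimension of a subspace to that of its ambient space its *rate*. Passing to a subspace if necessary, we see that one of the maps takes rate $\sigma$ to rate at least $(1+\eta)\min(\sigma,1/2)$. Let $r$ be the least positive integer with $(1+\eta)^{r-1}\gamma\ge1/2$, and take all compositions of $r$ such steps. This proves Lemma 2 with $D=(d_0+2)^r$ and $\beta=\eta/2$. ∎
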